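\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{RSAC}{Ring Specific Abhyankar Conjecture}
\newtheorem*{Elk}{Elkik's Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sw}{\operatorname{Sw}}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cD}{\mathcal{D}}
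\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}

\title{Galois groups over the open $p$-adic disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask which finite groups are Galois groups of \'etale covers of the open $p$-adic disc over a fixed discretely valued field $K$ with algebraically closed residue field. In equal characteristic, or if $K$ may be enlarged, every quasi-$p$ group occurs, as Abhyankar's conjecture predicts. We show that this fails over every $K$ of mixed characteristic: the cohomology of the group must be bounded by the Swan conductors of an extension of $K$. If $\zeta_p\notin K$, this is the only obstruction for solvable quasi-$p$ groups. For every $K$, we list the solvable quasi-$p$ groups with elementary abelian Sylow $p$-subgroups that occur. The main tool is a Grothendieck--Ogg--Shafarevich formula in which $p$ plays the role of the coordinate, proved with the field of norms.
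\end{abstract}

\section{Introduction}

Let $R$ be a complete discrete valuation ring whose residue field $k$ is algebraically closed of characteristic $p>0$ and whose fraction field $K$ has characteristic zero. Write $e$ for the absolute ramification index of $K$, and $D_K:=\Spec(R[[Z]]\otimes K)$ for the open $p$-adic disc. We say that a finite group \emph{occurs over $K$} if it is the Galois group of a connected finite \'etale cover of $D_K$. Our main result (Theorem~\ref{Main}) gives a necessary condition for an arbitrary finite group to occur. When $\zeta_p\notin K$, it shows that the condition is also sufficient for solvable quasi-$p$ groups. (A group is \emph{quasi-$p$} if it is generated by its Sylow $p$-subgroups.)

The condition involves only the Galois theory of $K$. It asks for a Galois extension of $K$ whose group $I$ is a subgroup of $G$, such that
\begin{equation}\label{intro}
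\dim\{\text{crossed homomorphisms } G\to M \text{ vanishing on } I\}\ \le\ \Sw(M|_I)
\end{equation}
for every prime $\ell\ne p$ and every simple $\F_\ell[G]$-module $M$. Here $\Sw$ is the Swan conductor. In characteristic $p$, Swan conductors can be made as large as one likes. Over $K$ they are bounded in terms of $e$, and (\ref{intro}) is a real restriction.

Our starting point is Corry's paper \cite{Co}, which uses the field of norms to compare the behavior of a cover at the boundary of $D_K$ with its fibers in characteristic zero. We also compare the boundary with a fiber, but we exchange the roles of $p$ and $Z$. Enlarging $k((z))$ to its algebraic closure turns $D_K$ into a version of the curve of Fargues and Fontaine \cite{FF}, which behaves like an affine line with coordinate $1/p$. We prove that the Euler characteristic of a local system on this curve is the Swan conductor of its fiber at $Z=0$ minus its Swan conductor at the boundary (Theorem~\ref{index}).

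The motivation comes from two conjectures on wild covers. The Oort Conjecture, that cyclic covers lift to characteristic zero over some ring, was proved by Obus--Wewers and Pop \cite{OW}, \cite{Po}. The aim of \cite{Co} was a ring specific form, in which the ring is fixed in advance. Abhyankar's Conjecture, that every quasi-$p$ group is a Galois group over the affine line in characteristic $p$, was proved by Serre \cite{Se4} for solvable groups and by Raynaud \cite{Ra} in general. Its local version, over $k[[x,Z]][1/x]$, was proved by Harbater and Stevenson \cite{HS}, although the analogue for a divisor with several branches is false \cite{HP}; see \cite{HOPS} for a survey. Raynaud's theorem also implies that every quasi-$p$ group occurs over \emph{some} $K$ (Remark~\ref{large}). Replacing $x$ by a uniformizer of $R$ thus suggests the following statement, which we name after the model of \cite{Co}.

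\begin{RSAC}
Every quasi-$p$ group occurs over $K$.
\end{RSAC}

We show that this is false for every $K$, and we find the exact point of failure in the simplest family. If $V$ is a faithful simple $\F_\ell[\Z/p]$-module, then
$$
V^m\rtimes\Z/p \ \text{ occurs over } K\quad\Longleftrightarrow\quad m\le e+\left\lfloor\frac{e-1}{p-1}\right\rfloor .
$$
Earlier work on the fundamental groups of formal fibers, such as \cite{Sa}, concerns the geometric fundamental group, where this phenomenon cannot be seen.

Section~\ref{sec:FON} sets up the field of norms in families and relates it to the disc. Section~\ref{sec:ell} proves the index formula. It is a mixed characteristic analogue of the formula of Deligne and Kato \cite{La}, \cite{Ka}, and its proof uses a trace formula in the style of Huber \cite{Hu}. Section~\ref{sec:p} treats $p$-torsion coefficients with the $(\vp,\Gamma)$-modules of Fontaine, Herr and Cherbonnier--Colmez \cite{Fo}, \cite{He}, \cite{CC}. Section~\ref{sec:MT} proves the main theorem, building solvable covers one chief factor at a time as in \cite{Se4}. The consequences for Abhyankar's Conjecture are in section~\ref{sec:Ab}.

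\subsection{Notation}

\begin{itemize}
\item[-] $\varpi$ is a uniformizer of $R$, and $\ell$ is always a prime different from $p$;
\item[-] $G_E$ is the absolute Galois group of a field $E$;
\item[-] Galois modules are finite, and homomorphisms and cocycles are continuous;
\item[-] if $\iota:\Delta\to\Phi$ is a homomorphism and $M$ is a $\Phi$-module, then $Z^1(\Phi,\iota;M)$ is the group of cocycles $\Phi\to M$ that vanish on $\iota(\Delta)$;
\item[-] if $E$ is a complete discretely valued field with algebraically closed residue field, $\rho:G_E\to G$ is a homomorphism and $M$ is an $\F_\ell[G]$-module, then $\Sw(\rho,M)$ is the Swan conductor of $M$ as a $G_E$-module; we call $\rho$ \emph{tame} if its image has order prime to $p$.
\end{itemize}
For such $E$, the group $G_E$ has cohomological dimension $\le 1$. If $M$ is an $\F_\ell[G_E]$-module, then $H^0(E,M)$ and $H^1(E,M)$ have the same dimension, so $\dim Z^1(G_E,M)=\dim M$.

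\section{The Field of Norms in Families}\label{sec:FON}

\subsection{Perfect bases}

For a perfect $k$-algebra $S$, set
$$
A(S):=W(S)\otimes_{W(k)}R,\qquad U(S):=\Spec A(S)[1/p].
$$
If $S=\kappa$ is a field, then $K_\kappa:=A(\kappa)[1/p]$ is a complete discretely valued field with uniformizer $\varpi$ and residue field $\kappa$. Thus a cover of $U(S)$ is a family of extensions of $K$, parametrized by $\Spec S$. We will often use the following result.

\begin{Elk}[\cite{GR}, Proposition 5.4.53]
Let $t$ be a non-zero-divisor in a ring $A$ that is henselian along $tA$, and let $\widehat A$ be the $t$-adic completion. Then base change is an equivalence between the finite \'etale covers of $A[1/t]$ and those of $\widehat A[1/t]$.
\end{Elk}

Let $L$ be either $K(\zeta_{p^\infty})$ or the $\Z_p$-extension of $K$ that it contains, and put $\Gamma:=\mathrm{Gal}(L|K)$. Identify the field of norms $X_K(L)$ of \cite{W} with $k((t))$. Then $\Gamma$ acts $S$-linearly on $S((t)):=S[[t]][1/t]$ by substitutions in $t$.

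\begin{prop}\label{tilt}
There is an equivalence between the finite \'etale covers of $U(S)\otimes_KL$ and those of $\Spec S((t))$. It is natural in $S$ and compatible with $\Gamma$. When $S$ is a field, it is the field of norms functor.
\end{prop}

\begin{proof}
Let $R_L$ be the valuation ring of $L$. By Elkik's Theorem we may replace $A(S)\otimes_RR_L$ by its $\varpi$-adic completion. Modulo $\varpi$ this ring is $S\otimes_kR_L/\varpi$. Since $S$ is perfect, inverting $p$ gives a perfectoid $\widehat L$-algebra, whose tilt is obtained from the $t$-adic completion of $\bigcup_nS[[t^{1/p^n}]]$ by inverting $t$. Tilting preserves the category of finite \'etale covers (\cite{Sc}, Theorem 7.9; \cite{KL}, Theorem 3.6.21). Elkik's Theorem and invariance under purely inseparable extensions bring us to $S((t))$. The last assertion is the comparison in \cite{W}, section 4.
\end{proof}

For a finite \'etale cover $V\to U(S)$, we write $V^\flat$ for the cover of $\Spec S((t))$ corresponding to $V\otimes_KL$. It carries a semilinear action of $\Gamma$. The action is $t$-adically continuous, because the action on the perfectoid cover is continuous. We use the same notation for \'etale algebras.

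\subsection{Comparison with the open $p$-adic disc}

Let $\Omega$ be an algebraic closure of $k((z))$, with valuation ring $O$ and maximal ideal $\m$. The letter $F$ will denote a finite extension of $k((z))$ in $\Omega$, with valuation ring $O_F=k[[z_F]]$. Put
$$
U:=U(O),\qquad \Pi:=\pi_1(U).
$$
The maps $O\to\Omega$ and $O\to k$ give homomorphisms
$$
\iota_\infty:G_{K_\Omega}\to\Pi,\qquad \iota_0:G_K\to\Pi,
$$
which we think of as the boundary and the origin of the disc. For a homomorphism $\alpha$ defined on $\Pi$, we write $\alpha_\infty:=\alpha\iota_\infty$ and $\alpha_0:=\alpha\iota_0$.

\begin{lem}\label{descend}
Every finite \'etale cover of $O((t))$ descends to some $O_F((t))$, and base change of covers from $O_F((t))$ to $O((t))$ is fully faithful.
\end{lem}

\begin{proof}
The ring $O[[t]]$ is the $t$-adic completion of $\bigcup_FO_F[[t]]$. By Elkik's Theorem, it remains to show that a connected \'etale cover of $O_F((t))$ stays connected over $O_{F'}((t))$ for $F'|F$ finite. On the cover, $z_F$ is a uniformizer at each prime containing it. So an Eisenstein polynomial defining $F'|F$ stays irreducible over the function field of the cover.
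\end{proof}

\begin{prop}\label{disc}
A finite group $G$ occurs over $K$ if and only if there is a surjection $\alpha:\Pi\to G$. If $G$ is quasi-$p$ and $\alpha_0$ is tame, then the cover of $D_K$ can be taken to be geometrically connected.
\end{prop}

\begin{proof}
Let $S_F$ be the perfection of $O_F$. Then $A(O)$ is the $\varpi$-adic completion of $\bigcup_FA(S_F)$, and $A(S_F)$ is the $\varpi$-adic completion of $\bigcup_nR[[Z^{1/p^n}]]$, with $Z=[z_F]$. By Elkik's Theorem, a connected $G$-cover of $U$ descends to $R[[Z^{1/p^n}]]\otimes K$ for some $F$ and $n$. This is a copy of $D_K$, and the fiber at its origin is given by $\alpha_0$. The Galois group of the field of constants is a quotient of both $G$ and the image of $\alpha_0$. This gives the last assertion.

Conversely, take a connected $G$-cover of $D_K$ and let $F=k((z))$. The cover stays connected when we adjoin the $Z^{1/p^n}$, by the Eisenstein argument just used. It therefore gives a connected cover $V$ of $U(S_F)$. Connectedness of $V$ means that $\Gamma$ is transitive on the components of $V^\flat$. By Lemma~\ref{descend}, this persists over $O$.
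\end{proof}

Finally, extensions of $K_\Omega$ show no more ramification than those of $K$.

\begin{lem}\label{special}
If $E|K_\Omega$ is a finite Galois extension with group $I$, then $K$ has a Galois extension with group $I$ and the same ramification filtration.
\end{lem}

\begin{proof}
Write the valuation ring of $E$ as $A(\Omega)[x]/(f)$ with $f$ Eisenstein, and write $g(x)=P_g(x)$ for $g\in I$, with $\deg P_g<\deg f$. For large $n$, consider the following conditions on $f$ and the $P_g$: the polynomial $f$ is Eisenstein; $f(P_g)\equiv0$ and the $P_g$ compose according to the law of $I$, modulo $(f,\varpi^n)$; and each $P_g(x)-x$ with $g\neq1$ has its given valuation. These are constructible conditions, defined over $k$, on finitely many Teichm\"uller digits of the coefficients. They have a solution over $\Omega$, hence over $k$. The valuation of $f'(x)$ is bounded in terms of $e$ and $|I|$. So for $n$ large, Hensel's Lemma turns the new $P_g$ into automorphisms with the same group law and ramification numbers.
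\end{proof}

\section{An Index Formula}\label{sec:ell}

\begin{thm}\label{index}
Let $M$ be an $\F_\ell[\Pi]$-module. Then
\begin{enumerate}
\item $H^2(\Pi,M)=0$;
\item each of the restriction maps $H^1(\Pi,M)\to H^1(K_\Omega,M)$ and $H^1(\Pi,M)\to H^1(K,M)$ is surjective;
\item $\dim Z^1(\Pi,\iota_\infty;M)=\Sw(\iota_\infty,M)-\Sw(\iota_0,M)$.
\end{enumerate}
\end{thm}

In this section $L|K$ is the cyclotomic $\Z_p$-extension. The proof has four steps.
\begin{itemize}
\item[A)] Use the field of norms to replace a cover of $U$ by an analytic curve in characteristic $p$ with an action of $\Gamma$. This gives parts 1 and 2.
\item[B)] Compute traces on the cohomology of that curve.
\item[C)] Average over $\Gamma$, to return to characteristic zero.
\item[D)] Pass from $\Q_\ell$-characters to $\F_\ell$-coefficients.
\end{itemize}

\noindent
A) Let $V\to U$ be a connected finite \'etale cover. Let $E_\infty$ and $E_0$ be its fibers, which are \'etale algebras over $K_\Omega$ and $K$. By Lemma~\ref{descend}, the cover $V^\flat$ descends to some $O_F((t))$, together with its automorphisms and its $\Gamma$-action. Let $B$ be the normalization of $O_F[[t]]$ in the descended cover. After enlarging $F$, we may assume that $B/z_FB$ is reduced and that $B$ stays normal under all further extensions of $F$. The generic fiber of $\mathrm{Spf}\,B$, taken over the completion of $\Omega$, is then a smooth Berkovich curve $\overline W$, finite over the open unit disc with coordinate $t$. Let $W\subset\overline W$ be the complement of the points over $t=0$, which we call punctures.

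We use the standard description of formal fibers of curves (\cite{BL}; \cite{Be}, section 3). The curve $\overline W$ is the complement of finitely many disjoint closed discs in a smooth proper curve, and its ends correspond to the branches of $B/z_FB$. Its cohomology with coefficients prime to $p$ is the stalk of the nearby cycles. In the same way $H^i(W,\Z/\ell^n)=H^i(X_\Omega,\Z/\ell^n)$, where $X:=\Spec(B[1/t]\otimes_{O_F}O)$ and $X_\Omega$ is its generic fiber. Note that the punctures correspond to the factors of $E_\infty^\flat$, and the ends to the factors of $E_0^\flat$.

The local rings of $X$ at the points outside $X_\Omega$ are valuation rings with divisible value group. Hence $X$ and $X_\Omega$ have the same cohomology with coefficients in $\Z/\ell^n$. Also $X$ and $V^\flat$ have the same finite \'etale covers, by Elkik's Theorem. Since $\Gamma$ is a pro-$p$ group, we obtain maps
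\begin{equation}\label{compare}
H^i(\pi_1(V),\Z/\ell^n)\longrightarrow H^i(W,\Z/\ell^n)^\Gamma
\end{equation}
that are bijective for $i\le1$ and injective for $i=2$. Now $H^1(W,\F_\ell)$ is finite and $H^2(W,\F_\ell)=0$. As $V$ is arbitrary, a Sylow $\ell$-subgroup of $\Pi$ has vanishing $H^2$ with coefficients in $\F_\ell$. Thus $\mathrm{cd}_\ell\,\Pi\le1$, which is part 1.

On a component of $W$, the residues of a class in $H^1(W,\mu_\ell)$ at the punctures and ends are subject only to the condition that their sum is zero. Each component has at least one puncture and at least one end. So $H^1(W,\F_\ell)$ surjects onto $H^1(E^\flat_\infty,\F_\ell)$, and also onto $H^1(E_0^\flat,\F_\ell)$. Taking $\Gamma$-invariants and applying Shapiro's Lemma proves part 2 for permutation modules. Every module is a quotient of a permutation module, and $H^1(K_\kappa,-)$ is right exact for $\kappa=\Omega,k$. Part 2 follows.

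\medskip\noindent
B) Now let $V\to U$ be Galois with group $G$, so that $G\times\Gamma$ acts on $W$. Suppose that an automorphism $s$ of a finite product $E$ of complete discretely valued fields acts on each factor that it preserves nontrivially, but trivially on the residue field. We put
$$
\sigma(s,E):=\sum\bigl(\nu(s(u)-u)-1\bigr),
$$
where the sum is over the preserved factors, $\nu$ is the normalized valuation of the factor, and $u$ is a uniformizer. For a curve $Y$, let $\tr(s|Y)$ denote the alternating trace of $s$ on $H^*(Y,\Q_\ell)$.

\begin{lem}[compare \cite{Hu}]\label{trace}
If $s=(g,\gamma)$ with $\gamma\ne1$, then $\tr(s|W)=\sigma(s,E^\flat_\infty)-\sigma(s,E_0^\flat)$.
\end{lem}

\begin{proof}
Take the smallest semistable vertex set of $\overline W$ that contains the points over the Gauss point of the disc $|t|\le|z|$ (see \cite{Te}). It is stable under $s$, and its complement is a disjoint union of open discs and finitely many open annuli. Let $\eta$ be an end of one of these pieces $Y$, and suppose that $s$ fixes $\eta$. Choose a coordinate $u$ near $\eta$ whose absolute value decreases as one moves into $Y$. Let $i_\eta$ be the exponent of the term of the Laurent series $s(u)-u$ that dominates near $\eta$; it does not depend on $u$.

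If $s$ preserves $Y$, then the number of its fixed points in $Y$, with multiplicity, is
\begin{equation}\label{piece}
\mathrm{Fix}(Y)=\tr(s|Y)+\sum_{\eta}(i_\eta-1),
\end{equation}
summed over the fixed ends of $Y$. Indeed, by Weierstrass Preparation, $s(u)-u$ has $i_\eta$ zeros on a disc, $i_\eta+i_{\eta'}-2$ zeros on an annulus whose ends are fixed, and $2$ zeros on an annulus whose ends are exchanged. The traces in these three cases are $1$, $0$ and $2$.

Next let $v$ be a fixed vertex, with smooth proper residue curve $C_v$. The ends adjacent to $v$ correspond to the points of $C_v$, and
\begin{equation}\label{vertex}
\tr(s|C_v)=\sum_\eta i_\eta ,
\end{equation}
summed over those that are fixed. If $s$ acts nontrivially on $C_v$, this is the Lefschetz formula. Otherwise $s-1$, divided by a suitable constant, reduces to a nonzero derivation of the function field of $C_v$. Its order at $\eta$ is $i_\eta$, so both sides equal the degree of the tangent bundle.

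By Mayer--Vietoris, $\tr(s|\overline W)=\sum_v\tr(s|C_v)+\sum_Y(\tr(s|Y)-n_Y)$, where $v$ and $Y$ are preserved by $s$, and $n_Y$ counts the fixed ends of $Y$ adjacent to a vertex. Substituting (\ref{piece}) and (\ref{vertex}), everything cancels except the fixed points and the ends of $\overline W$:
$$
\tr(s|\overline W)=\mathrm{Fix}(\overline W)-\sigma(s,E_0^\flat).
$$
Since $\gamma(t)-t$ is a nonzero element of $k[[t]]$, it has no zero with $0<|t|<1$. So every fixed point is a puncture. Removing a fixed puncture lowers the trace by $1$, and the lemma follows.
\end{proof}

\noindent
C) Let $\kappa$ be $\Omega$ or $k$, and let $E$ be a $G$-Galois algebra over $K_\kappa$. Write $\sw_E$ for the character of $G$ induced from the Swan character of one factor of $E$. Then $\sw_E(g)=-\sigma(g,E)$ for $g\ne1$, and $\sum_g\sw_E(g)=0$. Give $\Gamma$ its Haar measure of volume $1$.

\begin{lem}\label{average}
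If $g\neq1$, then $\int_\Gamma\sigma((g,\gamma),E^\flat)\,d\gamma=\sigma(g,E)$.
\end{lem}

\begin{proof}
Let $K_n$ be the layer of $L|K$ of degree $p^n$, with group $\Gamma_n$, and let $E_n:=E\otimes_KK_n$. The Swan character of a quotient is obtained by averaging over cosets (\cite{Se1}, VI.2). Hence
$$
\sigma(g,E)=p^{-n}\sum_{\gamma\in\Gamma_n}\sigma((g,\gamma),E_n).
$$
For $n$ large, the factors of $E_n$ correspond bijectively to those of $E^\flat$. By \cite{W}, 2.2--2.3, corresponding factors have equivariantly isomorphic valuation rings modulo the $r_n$th powers of their maximal ideals, where $r_n\to\infty$. So the numbers $\nu(s(u)-u)$ for $E_n$ and $E^\flat$ agree whenever one of them is less than $r_n$.

For $s=(g,\gamma)$ with $g\ne1$, these numbers are finite on $E^\flat$. They are therefore locally constant in $\gamma$, and so bounded. Thus for $n$ large, $\sigma((g,\gamma),E_n)=\sigma((g,\gamma),E^\flat)$ for all $\gamma$.
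\end{proof}

Let $\chi$ be the character of $G$ on $H^1(V,\Q_\ell)-H^0(V,\Q_\ell)$. By (\ref{compare}), we have $\chi(g)=-\int_\Gamma\tr((g,\gamma)|W)\,d\gamma$. The two lemmas give
\begin{equation}\label{char}
\chi=\sw_{E_\infty}-\sw_{E_0}
\end{equation}
at every $g\ne1$. For the trivial cover, $W$ is the punctured disc, and $\Gamma$ acts trivially on its cohomology. So $H^0(U,\Q_\ell)$ and $H^1(U,\Q_\ell)$ both have dimension one, and $\sum_g\chi(g)=0$. Hence (\ref{char}) holds at $g=1$ as well.

\medskip\noindent
D) Choose $V$ so that $\Pi$ acts on $M$ through $G$. Since $\mathrm{cd}_\ell\,\Pi\le1$, the augmentation ideal of $\Z_\ell[[\Pi]]$ is projective. Let $Q$ be its base change to $\Z_\ell[G]$. Then $\Hom_G(Q,M)=Z^1(\Pi,M)$, and there is an exact sequence
$$
0\to H_1(V,\Z_\ell)\to Q\to\Z_\ell[G]\to\Z_\ell\to0 .
$$
So $Q$ is finitely generated and projective. By (\ref{char}), its character is the regular character plus $\sw_{E_\infty}-\sw_{E_0}$. Each $\sw_E$ is the character of a projective $\Z_\ell[G]$-module $P_E$, and $\dim\Hom_G(P_E,M)$ is the Swan conductor of $M$ (\cite{Se2}, 19.2--19.3). Projective modules are determined by their characters, so
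$$
\dim Z^1(\Pi,M)=\dim M+\Sw(\iota_\infty,M)-\Sw(\iota_0,M).
$$
By part 2, $Z^1(\Pi,M)$ surjects onto $Z^1(G_{K_\Omega},M)$, which has dimension $\dim M$. This proves part 3, and completes the proof of Theorem~\ref{index}.\qed

\section{Cohomology with $p$-Torsion Coefficients}\label{sec:p}

In this section $p$ is odd and $M$ is an $\F_p[\Pi]$-module. Put $H:=H^1(K_\Omega,M)$. Let $H_O\subset H$ consist of the restrictions of those classes in $H^1(\Pi,M)$ that vanish in $H^1(K,M)$.

\begin{prop}\label{ptors}
There is a set of additive maps $c:\Omega\to H$, called \emph{lines}, which depends only on the $G_{K_\Omega}$-module $M$, such that the following hold.
\begin{enumerate}
\item $H^2(\Pi,M)=0$, and $H^1(\Pi,M)\to H^1(K,M)$ is surjective.
\item If $c$ is a line, then $c(a)\in H_O$ for all sufficiently small $a\in\Omega$.
\item If $\Hom_\Pi(M,\mu_p)=0$, then $H$ is generated by $H_O$ and the images of the lines.
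\item If $M\ne0$, then some line has countable kernel.
\end{enumerate}
\end{prop}

The idea, familiar from Serre's geometric class field theory, is that $H$ behaves like the group of points of a perfect unipotent group. An \emph{additive polynomial} will mean a finite sum of terms $cx^{p^i}$, where $x$ is one of the variables and $i\in\Z$. Algebraic groups are taken up to perfection, as in \cite{Se3}.

\begin{lem}\label{flat}
Let $f:\Ga^m\to\Ga^n$ be given by additive polynomials over $O$. If $f$ is surjective on $\Omega$-points and on $k$-points, then $f(O^m)=O^n$ and $f(\m^m)=\m^n$.
\end{lem}

\begin{proof}
After composing with a power of Frobenius, $f$ is a homomorphism of smooth group schemes over some $O_F$. It is surjective, hence flat, on both fibers, so it is flat. Given $y\in O^n$, enlarge $F$ to contain its coordinates. Then $f^{-1}(y)$ is flat and of finite type over $O_F$, so each of its $k$-points lifts to an $O$-point. If $y\in\m^n$, lift the point $0$.
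\end{proof}

\noindent
\emph{Proof of Proposition~\ref{ptors}.}
Inducing $M$ from $K$ to $W(k)[1/p]$ changes none of the groups in the statement, by Shapiro's Lemma. So we may assume $R=W(k)$. Take $L=K(\zeta_{p^\infty})$, and choose $t$ so that $a\in\Gamma=\Z_p^\times$ acts by $1+t\mapsto(1+t)^a$. Let $\gamma$ be a topological generator of $\Gamma$. The letter $S$ will denote a perfect $O$-algebra.

\medskip\noindent
A) \emph{The Herr complex.} By Proposition~\ref{tilt}, $M$ gives a finite projective $O((t))$-module $\cD$ with an \'etale Frobenius $\vp$ and a commuting continuous action of $\Gamma$. Put $\cD(S):=\cD\otimes_{O((t))} S((t))$. By Artin--Schreier theory and Hochschild--Serre, as in \cite{He}, the complex
$$
C(S):\quad \cD(S)\xrightarrow{\ u\mapsto((\gamma-1)u,\,(1-\vp)u)\ }\cD(S)^2\xrightarrow{\ (x,y)\mapsto(\vp-1)x+(\gamma-1)y\ }\cD(S)
$$
computes $H^*(\pi_1(U(S)),M)$ for $S=O,\Omega,k$, compatibly with restriction.

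Write $\cD(S)$ as the image of a projector $\ve$, defined over $O((t))$, on $\cE(S):=S((t))^d$. Let $\ord$ be the $t$-adic order on $\cE(S)$. Each $x\in\cD(S)$ is uniquely $\sum_{i=0}^{p-1}(1+t)^i\vp(x_i)$, and we put $\psi(x):=x_0$. For a constant $c_0$ independent of $S$,
\begin{equation}\label{orders}
\ord\vp(x)\ge p\ord x-c_0,\qquad \ord\psi(x)\ge p^{-1}\ord x-c_0 .
\end{equation}

As in \cite{CC}, the operator $\gamma-1$ is bijective on $\cD(S)^{\psi=0}$. To see this, let $\tau=\gamma^{(p-1)p^{m-1}}=1+up^m$, where $u\in\Z_p^\times$. For $m$ large, $\tau-1$ raises $\ord$ by at least $2$. The module $\cD(S)^{\psi=0}$ is the direct sum of the $(1+t)^i\vp^m\cD(S)$ with $0<i<p^m$ prime to $p$, and
$$
(\tau-1)\bigl((1+t)^i\vp^m(x)\bigr)=(1+t)^i\vp^m\bigl((1+t)^{iu}\tau x-x\bigr).
$$
The operator $(1+t)^{iu}\tau-1$ is the sum of multiplication by $(1+t)^{iu}-1$, which is $t$ times a unit, and an operator raising $\ord$ by at least $2$. So it is bijective. Hence $\tau-1$ is bijective on $\cD(S)^{\psi=0}$, and so is its factor $\gamma-1$.

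\medskip\noindent
B) \emph{A finite-dimensional model.} All the maps constructed in this step are additive and natural in $S$. By Yoneda's Lemma, on inputs with bounded poles, each coefficient of the output is then an additive polynomial over $O$ in finitely many coefficients of the input, and the output has bounded poles. In particular these maps are $t$-adically continuous.

Define $\Theta:\cE^3\to\cE$ by
$$
\Theta(x,y,w):=(\vp-1)\ve x+(\gamma-1)\ve y+(1-\ve)w .
$$
Its cokernel is $H^2(C)$, and an element $(x,y,w)$ of its kernel gives the cocycle $(\ve x,\ve y)$. Fix a large $n$, and let $T\subset\cE$ be spanned by the monomials of degree in $[-n,n)$. We construct $h:\cE\to\cE^3$ such that $q:=1-\Theta h$ is a projection onto $T$ that kills $t^nS[[t]]^d$.

On $T$, put $h=0$. On $t^nS[[t]]^d$, put $h(v)=(-\sum_{i\ge0}\vp^i\ve v,\,0,\,v)$; the sum converges by (\ref{orders}), and $\Theta h(v)=v$. For a monomial $v$ of degree less than $-n$, choose $m$, depending only on the degree, with $\ord\psi^m\ve v\ge-n$. Since $1-\psi=(\vp-1)\psi+(1-\vp\psi)$, we have
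$$
v-\psi^m\ve v=\Theta\Bigl(\sum_{i=1}^m\psi^i\ve v,\ (\gamma-1)^{-1}(1-\vp\psi)\sum_{i=0}^{m-1}\psi^i\ve v,\ v\Bigr).
$$
Let $h(v)$ be this triple plus $h(\psi^m\ve v)$.

Put $f:=q\Theta:\cE^3\to T$. Since $\ker q\subset\mathrm{im}\,\Theta$, the cokernel of $f$ is $H^2(C)$. If $f(x)=0$, then $x-h\Theta x\in\ker\Theta$; let $\cl(x)\in H^1(C)$ be its class. For a cocycle $(x,y)$, the class $\cl(x,y,0)$ is that of $(x,y)$. Both $f$ and $\cl$ kill all elements of large enough order, because a cocycle $(x,y)$ of large order is the coboundary of $\sum_{i\ge0}\vp^iy$.

Let $X_j\subset\cE^3$ be spanned by the monomials of degree in $[-j,j)$, and let $\cK_j$ be the kernel of $f:X_j\to T$. We have shown that
\begin{equation}\label{model}
H^2(C(S))=T(S)\Big/\bigcup_jf(X_j(S)),\qquad H^1(C(S))=\bigcup_j\cl(\cK_j(S)).
\end{equation}
For $\kappa=\Omega,k$ we have $H^2(K_\kappa,M)=0$. So the connected closed subgroups $f(X_j(\kappa))$ exhaust $T(\kappa)$, and one of them equals $T(\kappa)$. From now on $j$ is so large that $f:X_j\to T$ is surjective over both $\Omega$ and $k$.

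\medskip\noindent
C) \emph{Parts 1 and 2.} Lemma~\ref{flat} and (\ref{model}) give $H^2(\Pi,M)=0$. Any element of $\cK_j(k)$ lifts to some $x\in X_j(O)$ with $f(x)\in T(\m)$. By Lemma~\ref{flat}, we can correct $x$ by an element of $X_j(\m)$ so that $f(x)=0$. This proves part 1.

A \emph{line} is the map $\Omega\to H$ induced by an additive map from $S$ to the $1$-cocycles of $C(S)$ that is natural in the perfect $\Omega$-algebra $S$. This notion depends only on $\cD(\Omega)$. By truncation, the lines are exactly the composites of $\cl$ with homomorphisms $\Ga\to\cK_j$ over $\Omega$. Such a homomorphism sends small elements into $\cK_j(\m):=\cK_j(O)\cap X_j(\m)$, and $\cl(\cK_j(\m))\subset H_O$. This proves part 2.

Note also that the identity component $\cK_j^0$ of $\cK_j$ over $\Omega$ is a product of copies of $\Ga$. So $\cl(\cK^0_j(\Omega))$ is generated by images of lines.

\medskip\noindent
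D) \emph{Part 3.} Suppose that $\theta:H\to\F_p$ is a nonzero additive map that kills $H_O$ and all lines. We will construct a nonzero $\Pi$-homomorphism $M\to\mu_p$.

Call two additive polynomials \emph{congruent} if they differ by $a^p-a$ for an additive polynomial $a$. Each is congruent to a unique linear form, obtained by replacing $cx^{p^i}$ with $c^{p^{-i}}x$.

The character $\theta\circ\cl$ of $\cK_j(\Omega)$ kills $\cK_j^0(\Omega)$, and it is nonzero for $j$ large. Pushing out $0\to\cK_j\to X_j\to T\to0$ along it gives a nontrivial extension of $T$ by $\F_p$. Every such extension is the pullback of the Artin--Schreier isogeny by a linear form (\cite{Se3}, section 8). So there are a linear form $b\ne0$ on $T$ and an additive polynomial $a$ on $X_j$, both over $\Omega$, with
\begin{equation}\label{AS}
a^p-a=b\circ f,\qquad a|_{\cK_j}=\theta\circ\cl .
\end{equation}
These conditions determine $b$ up to congruence, hence uniquely. So $b$ does not depend on $j$.

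We claim that $b$ has coefficients in $O$. If not, write $b=\beta b_1$, where $|\beta|>1$ and $b_1$ has coefficients in $O$, one of them a unit. Comparing Gauss norms in (\ref{AS}) shows that $a_1:=\beta^{-1/p}a$ has coefficients in $O$. Put $\delta:=\beta^{1/p-1}\in\m$. Then $(f,a_1)$ maps $X_j$ to
$$
T':=\{(y,w)\in T\times\Ga : w^p-\delta w=b_1(y)\}.
$$
Solving for one coordinate of $y$ shows that $T'\cong\Ga^{\dim T}$ over $O$. The map $(f,a_1)$ is surjective over $\Omega$ and over $k$, because its image has dimension $\dim T$. By Lemma~\ref{flat}, the point $(0,\beta^{-1/p})\in T'(\m)$ is the image of some $x\in X_j(\m)$. Then $x\in\cK_j(\m)$ and $\theta(\cl(x))=a(x)=1$. This contradicts $\theta(H_O)=0$, and proves the claim.

Let $\lambda$ be the linear form on $\cE$ that is congruent to $b\circ q$, monomial by monomial. It is continuous, it has coefficients in $O$, and it is nonzero since it equals $b$ on $T$. By (\ref{AS}), $\lambda\circ\Theta$ is congruent to zero on every $X_j$. Considering the three arguments of $\Theta$ in turn, we find that $\lambda=\lambda\ve$, and that
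$$
\lambda(\gamma x)=\lambda(x),\qquad\lambda(\vp x)=\lambda(x)^p\qquad(x\in\cD).
$$
Now $\cD^\vee:=\Hom_{O((t))}\bigl(\cD,\,O((t))\frac{dt}{1+t}\bigr)$ is the $(\vp,\Gamma)$-module of $\Hom(M,\mu_p)$. There is a unique $\Lambda\in\cD^\vee$ with $\lambda(x)=\res\Lambda(x)$ for all $x\in\cD$, and $\Lambda\neq0$. The residue is $\gamma$-invariant, and $\res\Lambda(\vp x)=(\res(\psi\Lambda)(x))^p$ because $\psi$ acts on differentials as the Cartier operator. Hence $\gamma\Lambda=\Lambda$ and $\psi\Lambda=\Lambda$. The element $\Lambda-\vp\Lambda$ is then killed by both $\psi$ and $\gamma-1$, so it is zero by step A. Thus $\Lambda$ is a nonzero element of $H^0(\Pi,\Hom(M,\mu_p))$. This proves part 3.

\medskip\noindent
E) \emph{Part 4.} We first check that $H$ is uncountable. Since $H^1(K_\Omega,-)$ is right exact, we may assume for this that $M$ is a simple $G_{K_\Omega}$-module. Then $M$ and $\mu_p$ become trivial over a tame cyclic extension $E|K_\Omega$, of degree $m$ say, and $H$ is the group of Galois invariants in $E^\times/E^{\times p}\otimes M(-1)$. A generator of $\mathrm{Gal}(E|K_\Omega)$ acts on the $i$th graded piece of the units, which is a copy of $\Omega$, by $\zeta^i$ for a primitive $m$th root of unity $\zeta$. Its eigenvalues on $M(-1)$ are stable under $p$th powers, so they include $\zeta^{-i}$ for some $i$ prime to $p$ with $1\le i\le m$. That graded piece is a subquotient of $E^\times/E^{\times p}$. So $H$ has a nonzero $\Omega$-vector space as a subquotient, and $\Omega$ is uncountable.

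Each $\cK_j$ has finitely many components, so by (\ref{model}) some line $c$ is nonzero. Let $\Omega_0\subset\Omega$ be a countable algebraically closed field containing all coefficients of $c$ and of the matrices of $\ve$, $\vp$ and $\gamma$. Then $\ker c$ is stable under $\mathrm{Aut}(\Omega|\Omega_0)$. If it contained one element outside $\Omega_0$, it would contain all of them, and $c$ would be zero. Hence $\ker c\subset\Omega_0$.\qed

\section{The Main Theorem}\label{sec:MT}

\begin{defin}
Let $\kappa$ be $k$ or $\Omega$, and let $G$ be a finite group. A homomorphism $\rho:G_{K_\kappa}\to G$ is \emph{ample} if
$$
\dim Z^1(G,\rho;M)\le\Sw(\rho,M)
$$
for every $\ell\ne p$ and every simple $\F_\ell[G]$-module $M$.
\end{defin}

Ampleness passes to quotients of $G$, by inflation of cocycles. Put
$$
r:=e+\left\lfloor\frac{e-1}{p-1}\right\rfloor .
$$
This is the largest integer that is prime to $p$ and less than $ep/(p-1)$.

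\begin{thm}\label{Main}
Let $G$ be a finite group.
\begin{enumerate}
\item If $G$ occurs over $K$, then there is an ample homomorphism $G_K\to G$.
\item Suppose that $\zeta_p\notin K$, and that $G$ is solvable and quasi-$p$. Then $G$ occurs over $K$ if and only if there is an ample homomorphism $G_K\to G$.
\item Let $K$ be arbitrary, and suppose that $G$ is solvable and quasi-$p$, with elementary abelian Sylow $p$-subgroups. Then $G$ occurs over $K$ if and only if it is generated by Sylow $p$-subgroups $P_0,\dots,P_r$ together with one element of order prime to $p$ that centralizes $P_0$.
\end{enumerate}
The groups that occur in parts 2 and 3 are Galois groups of geometrically connected covers of $D_K$.
\end{thm}

Each step of the construction uses the following count, which goes back to Gasch\"utz \cite{Ga}.

\subsection{The Counting Argument}

Let $N$ be an abelian minimal normal subgroup of $G$. Suppose we are given homomorphisms $\iota:\Delta\to\Phi$ and $\rho:\Delta\to G$, and a surjection $\bar\alpha:\Phi\to G/N$. Consider the lifts $\alpha:\Phi\to G$ of $\bar\alpha$ with $\alpha\iota=\rho$, and assume that there is at least one. Then there are exactly $|Z^1(\Phi,\iota;N)|$ of them.

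A lift that is not surjective has as its image a complement to $N$ containing $\rho(\Delta)$, and it is determined by this complement. Each such complement $G_1$ is the zero set of a nonzero element of $Z^1(G,\rho;N)$, namely $ng\mapsto n$ for $n\in N$ and $g\in G_1$. So fewer than $|Z^1(G,\rho;N)|$ of the lifts fail to be surjective. We conclude that \emph{a surjective lift exists if $|Z^1(G,\rho;N)|\le|Z^1(\Phi,\iota;N)|$.}

\begin{lem}\label{ellstep}
Let $N$ be a minimal normal subgroup of $G$ that is an $\ell$-group. Let $\bar\alpha:\Pi\to G/N$ be surjective with $\bar\alpha_0$ tame, and let $\rho:G_{K_\Omega}\to G$ be an ample lift of $\bar\alpha_\infty$. Then $\bar\alpha$ has a surjective lift $\alpha$ with $\alpha_\infty=\rho$ and $\alpha_0$ tame.
\end{lem}

\begin{proof}
A lift with $\alpha_\infty=\rho$ exists by parts 1 and 2 of Theorem~\ref{index}. By part 3,
$$
\dim Z^1(\Pi,\iota_\infty;N)=\Sw(\rho,N)\ge\dim Z^1(G,\rho;N).
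$$
The Counting Argument gives a surjective lift. It is tame at the origin because $N$ has order prime to $p$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}

\noindent\emph{Proof of part 1}

\medskip\noindent
By Proposition~\ref{disc} there is a surjection $\alpha:\Pi\to G$. Inflation embeds $Z^1(G,\alpha_\infty;M)$ in $Z^1(\Pi,\iota_\infty;M)$. So Theorem~\ref{index} gives
\begin{equation}\label{nec}
\dim Z^1(G,\alpha_\infty;M)\le\Sw(\alpha_\infty,M)-\Sw(\alpha_0,M).
\end{equation}
Thus $\alpha_\infty$ is ample. Lemma~\ref{special} gives a homomorphism $G_K\to G$ with the same image and the same Swan conductors.

\medskip\noindent\emph{Proof of part 2}

\medskip\noindent
Let $\rho:G_K\to G$ be ample. Since $\zeta_p\notin K$, the prime $p$ is odd. We will not try to realize $\rho$ itself at the boundary. Instead we use two valuations of $\Omega$, and build a boundary homomorphism that specializes to $\rho$ at one of them and to a tame homomorphism at the other.

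Choose a $k$-automorphism of $\Omega$ sending $z$ to $z-1$, and let $O'$ be the image of $O$. Everything proved for $O$ holds for $O'$. Put $\Pi':=\pi_1(U(O'))$. Like $\Pi$, it receives maps $\iota'_\infty$ from $G_{K_\Omega}$ and $\iota_0'$ from $G_K$.

We prove by induction on $|G|$ that there are homomorphisms $\alpha:\Pi\to G$ and $\alpha':\Pi'\to G$ such that
\begin{equation}\label{claim}
\alpha\text{ is surjective},\qquad\alpha_0\text{ is tame},\qquad\alpha_\infty=\alpha'_\infty,\qquad\alpha'_0\text{ is conjugate to }\rho .
\end{equation}
By Proposition~\ref{disc}, this suffices. There is nothing to prove if $G$ is trivial. Otherwise let $N$ be a minimal normal subgroup, which is elementary abelian, and let $\bar\alpha,\bar\alpha'$ satisfy (\ref{claim}) for $G/N$. After conjugating $\rho$, we may assume that it lifts $\bar\alpha'_0$. By Theorem~\ref{index} or Proposition~\ref{ptors}, $H^2(\Pi',N)=0$ and $H^1(\Pi',N)$ surjects onto $H^1(K,N)$. So $\bar\alpha'$ has a lift $\alpha'$ with $\alpha'_0=\rho$.

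Suppose first that $N$ has order prime to $p$. We claim that $\alpha'_\infty$ is ample. For a simple $\F_\ell[G]$-module $M$, pullback by $\alpha'$ is a map
$$
Z^1(G,\alpha'_\infty;M)\to Z^1(\Pi',\iota'_\infty;M).
$$
A cocycle in the kernel vanishes on the image of $\alpha'$, hence on that of $\rho$. So the kernel has dimension at most $\Sw(\rho,M)$. The target has dimension $\Sw(\alpha'_\infty,M)-\Sw(\rho,M)$ by Theorem~\ref{index}. This proves the claim, and Lemma~\ref{ellstep} now provides $\alpha$.

Suppose next that $N$ is a $p$-group. The tame homomorphism $\bar\alpha_0$ has a tame lift by Schur--Zassenhaus. So by part 1 of Proposition~\ref{ptors}, $\bar\alpha$ has a lift $\alpha$ with $\alpha_0$ tame. The lifts $\alpha_\infty$ and $\alpha'_\infty$ differ by a cocycle, with a class in $H=H^1(K_\Omega,N)$. We may twist $\alpha$ and $\alpha'$ by cocycles whose classes vanish at the origin, since this only conjugates $\alpha_0$ and $\alpha_0'$. We claim that
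\begin{equation}\label{twoval}
H=H_O+H_{O'}\qquad\text{and}\qquad H_O\cap H_{O'}\text{ is infinite}.
\end{equation}
Granting this, there are infinitely many twists of $\alpha$ that agree at the boundary with a twist of $\alpha'$. Only finitely many lifts of $\bar\alpha$ fail to be surjective, so (\ref{claim}) can be achieved.

To prove (\ref{twoval}), note that $N$ is a simple $\Pi$-module on which $\Pi$ acts through a quasi-$p$ group. On $\mu_p$ it acts through a nontrivial group of order prime to $p$, because $\zeta_p\notin K$. Hence $\Hom_\Pi(N,\mu_p)=0$, and $H$ is generated by $H_O$ and the images of the lines.

Let $c$ be a line and $a\in\Omega$. Write $1=z^nu+(z-1)^nv$ with $u,v\in k[z]$. For $n$ large, $az^nu$ is small for $O$ and $a(z-1)^nv$ is small for $O'$. So $c(a)\in H_O+H_{O'}$, which gives the first assertion. For the second, take $c$ with countable kernel. For $n$ large, $c$ maps $z^n(z-1)^n(O\cap O')$ into $H_O\cap H_{O'}$. The ring $O\cap O'$ is uncountable, because inverting $z(z-1)$ in it gives $\Omega$. This proves (\ref{twoval}).

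\medskip\noindent\emph{Proof of part 3}

\medskip\noindent
Let $P$ be a Sylow $p$-subgroup of $G$, and let $J$ be the largest normal subgroup of order prime to $p$. By the Hall--Higman lemma, the largest normal $p$-subgroup of $G/J$ contains its own centralizer. Since $P$ is abelian, that subgroup is the image of $P$. Since $G$ is quasi-$p$, it follows that $G=J\rtimes P$.

Any $p$-subgroup of $G$ is conjugate under $J$ to its projection in $P$. So for $\rho:G_{K_\kappa}\to G$ and an $\F_\ell[G]$-module $M$,
\begin{equation}\label{sum}
\Sw(\rho,M)=\sum_{\chi\ne1}m_\chi\Sw(\rho,\chi),\qquad\sum_{\chi\ne1}m_\chi=\dim M/M^P=\dim Z^1(P,M),
\end{equation}
where $\chi$ runs over the $\overline\F_\ell$-characters of $P\cong G/J$, and $m_\chi$ is the multiplicity of $\chi$ in $M|_P$.

We recall the conductors of the characters of order $p$ of $G_{K_\kappa}$ (\cite{FV}, III.2). The Swan conductor is at most $r$, unless $\zeta_p\in K$ and the character is the Kummer character of an element of valuation prime to $p$. In that case it is $ep/(p-1)$. Moreover, the characters of conductor at most $r$, modulo those of smaller conductor, form a group isomorphic to $\kappa$.

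Suppose that $G$ occurs, and let $\alpha:\Pi\to G$ be the surjection obtained from a cover of $D_K$. If $\zeta_p\in K$, every $\Z/p$-cover of $D_K$ is given by $y^p=\varpi^iu$ with $u\in R[[Z]]^\times$, because $R[[Z]]$ is factorial. So the exceptional conductor appears at the boundary only if it also appears at the origin. In all cases, then, $\Sw(\alpha_\infty,\chi)-\Sw(\alpha_0,\chi)\le r$. By (\ref{nec}) and (\ref{sum}),
\begin{equation}\label{free}
\dim Z^1(G,\alpha_\infty;M)\le r\dim Z^1(P,M).
\end{equation}

Let $I$ be the image of $\alpha_\infty$. It surjects onto $G/J$. Otherwise some nontrivial simple $\F_\ell[G/J]$-module would be trivial on $I$, and its coboundaries would violate (\ref{nec}). As $I$ has a normal Sylow $p$-subgroup with cyclic quotient, we may assume that $I=P\times\langle c\rangle$ with $c\in J$.

Let $\Phi$ be the free product of $I$ and $r$ copies of $P$, with its natural surjection onto $G/J$. We lift this surjection along a chief series of $G$ through $J$, requiring it to be the natural map on $I$. At each step a lift exists, since the copies of $P$ lift to Sylow subgroups. For a chief factor $N$, the cocycles $\Phi\to N$ vanishing on $I$ form a space of dimension $r\dim Z^1(P,N)$. So by (\ref{free}) and the Counting Argument, the lift can be chosen surjective. The resulting surjection $\Phi\to G$ gives the required generators.

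Conversely, let $G$ be generated by $P=P_0,P_1,\dots,P_r$ and $c$, as in the statement. A cocycle vanishing on $P\times\langle c\rangle$ is determined by its restrictions to $P_1,\dots,P_r$. By (\ref{sum}), a surjection $G_{K_\kappa}\to P\times\langle c\rangle$ is therefore ample as a map to $G$ provided that every nontrivial character of $P$ has Swan conductor $r$. Such surjections exist because $\kappa$ is infinite. If $\zeta_p\notin K$, we conclude by part 2.

If $\zeta_p\in K$, let $P$ have rank $d$. The $p$th roots of the units $1+\varpi[z^i]\in A(O)$, for $1\le i\le d$, define a homomorphism $\bar\alpha:\Pi\to P$ with $\bar\alpha_0$ trivial. In $K_\Omega$, any product of these units with exponents not all divisible by $p$ has the form $1+\varpi u$ with $u$ a unit. Its Kummer character has Swan conductor $ep/(p-1)-1=r$. In particular $\bar\alpha_\infty$ is surjective, and together with a tame surjection onto $\langle c\rangle$ it defines an ample map $G_{K_\Omega}\to G$. Applying Lemma~\ref{ellstep} along a chief series through $J$ gives a surjection $\alpha:\Pi\to G$ with $\alpha_0$ tame.

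In parts 2 and 3 the surjections we constructed are tame at the origin. The last assertion of Theorem~\ref{Main} therefore follows from Proposition~\ref{disc}.\qed

\section{A Bound on Cohomology and Abhyankar's Conjecture}\label{sec:Ab}

Part 1 of Theorem~\ref{Main} gives a numerical restriction on all Galois groups over the disc, solvable or not.

\begin{cor}\label{bound}
Suppose that $G$ occurs over $K$, and that its Sylow $p$-subgroups have order $p^n$. Then every simple $\F_\ell[G]$-module $M$ satisfies
$$
\dim H^1(G,M)-\dim M^G\le e\Bigl(n+\frac1{p-1}\Bigr)\dim M .
$$
\end{cor}

\begin{proof}
Let $\rho:G_K\to G$ be ample, with image $I$. The left side equals $\dim Z^1(G,M)-\dim Z^1(G_K,M)$. So it is at most $\dim Z^1(G,\rho;M)\le\Sw(\rho,M)$. We may assume that $\rho$ is not tame. Then $\Sw(\rho,M)\le u\dim M$, where $u$ is the last upper break of $I$. If $i$ is the last lower break, the different has exponent $|I|(u+1)-(i+1)$. This exponent is at most $|I|-1+|I|ne$, and $i\le|I|e/(p-1)$ (\cite{Se1}, III.6 and IV.2). Hence $u\le ne+e/(p-1)$.
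\end{proof}

\begin{cor}\label{false}
Let $V$ be a faithful simple $\F_\ell[\Z/p]$-module. The quasi-$p$ group $V^m\rtimes\Z/p$ occurs over $K$ if and only if $m\le r$. In particular, the Ring Specific Abhyankar Conjecture is false for every $K$.
\end{cor}

\begin{proof}
The Sylow subgroup $P=\Z/p$ is its own centralizer. The subgroup generated by $P$ and its conjugates under $v_1,\dots,v_r\in V^m$ is the semidirect product of $P$ with the submodule generated by the $v_i$. As $V$ is a quotient field of $\F_\ell[\Z/p]$, the module $V^m$ needs exactly $m$ generators. Now apply part 3 of Theorem~\ref{Main}.
\end{proof}

For example, if $p=2$ and $R=W(k)$, then $S_3$ occurs, but the generalized dihedral group $(\Z/3)^2\rtimes\Z/2$ of order $18$ does not. Both are Galois groups over $k[[x,Z]][1/x]$.

\begin{rem}\label{large}
Each quasi-$p$ group $G$ occurs over all $K$ with $e$ sufficiently large. By \cite{Ra} there is a connected \'etale $G$-cover of $\Spec k[x]$. It lifts to the henselization of $W(k)[x]$ along $p$, which consists of overconvergent series, and so to a closed disc of radius greater than $1$. If this radius is at least $|\varpi|^{-1}$, the substitution $x=Z/\varpi$ gives a cover of $D_K$. It is connected because its restriction to $|x|\le1$ has connected reduction.
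\end{rem}

\begin{rem}
The necessary conditions in Corollaries~\ref{bound} and \ref{false} also apply to geometrically connected covers when the residue field is only perfect, for instance over $\Q_p$. Indeed, the normalization of $R[[Z]]$ in such a cover is a local ring with the same residue field as $R$. It stays local and normal when $R$ is replaced by its completed maximal unramified extension, so the cover stays connected.
\end{rem}

\begin{rem}
We have not proved a converse to part 1 of Theorem~\ref{Main} for nonsolvable groups. Nor have we classified the solvable groups when $\zeta_p\in K$, beyond those in part 3. In that case a central chief factor of order $p$ is isomorphic to $\mu_p$, and the Kummer class of $\varpi$ shows that the conclusion of part 3 of Proposition~\ref{ptors} fails for this module.
\end{rem}

\end{document}
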